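\documentclass[oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GG}{\mathbb G}
\newcommand{\HH}{\mathbb H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\sL}{\mathsf L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Sym}{\operatorname{Sym}}
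\newcommand{\Hh}{\operatorname{H}}
\newcommand{\Ii}{\operatorname{I}}
\newcommand{\Lip}{\mathrm{Lip}}

\begin{document}

\title[Effective rigidity of joinings]{Polynomially effective rigidity of joinings of higher rank torus actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a joinings theorem with a polynomial error term for rank two torus actions on products of $S$-arithmetic quotients of semisimple groups. An orbit whose coordinates are individually typical either equidistributes at a polynomial rate, or comes exponentially close to respecting an algebraic relation between two factors. In particular, disjoint actions are polynomially disjoint.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

A single diagonalizable element acting on a homogeneous space has a vast supply of joinings with any other system of the same kind. For two commuting elements the situation is entirely different. Einsiedler and Lindenstrauss \cite{EL}, extending their earlier work \cite{EL07}, proved that every ergodic joining of higher rank torus actions on $S$-arithmetic quotients is algebraic. Here a \emph{joining} is an invariant probability measure on the product whose marginals are the Haar measures, and the actions are \emph{disjoint} if the product measure is the only joining. Their theorem has become a basic tool for proving simultaneous equidistribution in number theory, see for instance \cite{AES,Khayutin}.

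The proof in \cite{EL} passes through the high and low entropy methods and Ratner's theorems, and it gives no rate. Polynomial rates are now available for various unipotent flows \cite{LMW,LMY}, and effective rigidity theorems for commuting endomorphisms of tori were proved in \cite{BLMV,Wang}. To our knowledge no rate was known in the joinings theorem, for any choice of the groups. In this paper we obtain a polynomial rate for all simply connected semisimple groups, over real and $p$-adic places alike.

We fix the following data. Let $S\ni\infty$ be a finite set of places of $\Q$. For $i=1,\dots,r$ let $\GG_i$ be a simply connected $\Q$-almost simple group with Lie algebra $\fg_i$. Let $\Gamma_i<\GG_i(\Q)$ be a congruence lattice in $G_i=\GG_i(\Q_S)$, and let $m_i$ be the Haar probability measure on $X_i=G_i/\Gamma_i$. The products over $i$ are denoted by $\GG,G,\Gamma,X,m$, and the projections by $\pi_i$. Let $a=(a_1,\dots,a_r):\Z^2\to G$ be a homomorphism such that each $a_i$ is proper. We assume that $a$ is of class-$\mathcal A'$ in the sense of \cite{EL}. That is, its image is diagonalizable at each place, with positive eigenvalues at $\infty$, and with eigenvalues at $p$ that are powers of one non-unit of $\Q_p^\times$. Actions of $\Z^d$ with $d>2$ can be treated by cutting a box into planar slices.

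An algebraic joining comes from an isomorphism between two of the groups. We need a finitary version of this notion. Fix a $\Gamma_i$-invariant lattice over the $S$-integers in each $\fg_i(\Q)$.

\begin{definition}\label{def:relation}
A \emph{relation} at $x=g\Gamma\in X$ is a map
\[
\Phi=\Ad(g_j)\circ\psi\circ\Ad(g_i)^{-1}:\fg_i(\Q_S)\to\fg_j(\Q_S),
\]
where $i\ne j$ and $\psi:\fg_i\to\fg_j$ is an isomorphism of Lie algebras over $\Q$. Its \emph{complexity} is the larger of its operator norm and the denominator of $\psi$ with respect to the fixed lattices.
\end{definition}

A relation determines a closed orbit of a proper subgroup of $G$ through $x$, namely of the graph of $\Phi$ times the remaining factors. If $\Phi$ is a relation at $x$, then
\[
n\cdot\Phi=\Ad a_j(n)\circ\Phi\circ\Ad a_i(n)^{-1}
\]
is a relation at $a(n)x$ with the same denominator.

\begin{definition}\label{def:algebraic}
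A point $x$ is \emph{$(\tau,\ell)$-algebraic} if there is a relation $\Phi$ at $x$ such that $n\cdot\Phi$ has complexity at most $e^{\tau\ell}$ for all $|n|\le\ell$.
\end{definition}

For small $\tau$ this forces $\Phi$ to intertwine $a_i$ and $a_j$ up to an error $e^{-c\ell}$. Write $[N]=\{0,\dots,N-1\}$, and let $\|f\|_{\Lip}$ be the sum of the supremum norm and the Lipschitz constant of $f$. Our main result is the following.

\begin{theorem}\label{main}
For every $\tau>0$ there is $\kappa>0$ with the following property. For all sufficiently large $N$ there are sets $B_i\subset X_i$ with $m_i(B_i)\le\exp(-N^\kappa)$ such that every $x=(x_1,\dots,x_r)$ with $x_i\notin B_i$ for all $i$ satisfies at least one of the following.
\begin{enumerate}
\item For every bounded Lipschitz function $f$ on $X$,
\begin{equation}\label{equi}
\Bigl|\frac1{N^2}\sum_{n\in[N]^2}f(a(n)x)-\int f\,dm\Bigr|\le N^{-\kappa}\|f\|_{\Lip}.
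\end{equation}
\item For some $n\in[N]^2$ and some integer $\ell\in[N^\kappa,N]$, the point $a(n)x$ is $(\tau,\ell)$-algebraic.
\end{enumerate}
\end{theorem}

The exceptional set is described one coordinate at a time. It is therefore small for \emph{every} measure with Haar marginals, however the coordinates are coupled. Nothing better than a power of $N$ is possible in \eqref{equi}, since for independent coordinates the fluctuations have order $N^{-1}$ by the central limit theorem \cite{BG}.

\begin{corollary}\label{cor:disjoint}
Suppose that the actions on $X_i$ and $X_j$ are disjoint for all $i\neq j$. Then, for small $\tau$, alternative \textup{(2)} does not occur. In particular there are sets $X_i'\subset X_i$ of full measure such that \eqref{equi} holds for every $x\in X_1'\times\dots\times X_r'$ and all sufficiently large $N$.
\end{corollary}

If the $\GG_i$ are pairwise non-isogenous, there are no relations at all. The proof of Theorem~\ref{main} uses neither \cite{EL} nor Ratner's theorems, so in this case it also gives a new proof of disjointness.

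We note two limitations. The exponent $\kappa$ is not explicit, because one step is proved by contradiction. Also, in case (2) we only locate the algebraic obstruction. We do not prove that the orbit is then polynomially close to a mixture of algebraic joinings.

\subsection{Arithmetic applications}
Invariant measures that arise in number theory are not exact joinings: their marginals are only close to Haar measure. Theorem~\ref{main} applies to them directly. Let $\mathrm{Alg}_N$ be the set of points that are $(\tau,\ell)$-algebraic for some integer $\ell\in[N^\kappa,N]$.

\begin{corollary}\label{cor:invariant}
For every $\tau>0$ there are $\kappa,c>0$ with the following property. Let $\mu$ be an $a(\Z^2)$-invariant probability measure on $X$ such that $|\pi_{i*}\mu(f)-m_i(f)|\le\varepsilon\|f\|_{\Lip}$ for all $i$ and all $f$. Then for $2\le N\le c\log(1/\varepsilon)$,
\[
|\mu(f)-m(f)|\ll\bigl(N^{-\kappa}+N^2\mu(\mathrm{Alg}_N)\bigr)\|f\|_{\Lip}.
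\]
If the actions are pairwise disjoint, then $|\mu(f)-m(f)|\ll(\log(1/\varepsilon))^{-\kappa}\|f\|_{\Lip}$ for $\varepsilon<1/2$.
\end{corollary}

Consider packets of torus orbits in a product of non-isogenous groups that are invariant under a fixed action $a$, as in the bounded case of \cite[Thm.~1.8]{EL}. If they equidistribute in each factor with a power saving in the discriminant $D$, then they equidistribute jointly with error $(\log D)^{-\kappa}$. For quaternionic groups, rates without fixed split primes have been obtained analytically, under the generalized Riemann hypothesis \cite{BB} or a zero-free region \cite{BBR}.

\subsection{Outline of the proof}
Let $\mu$ be the average over $[N]^2$ of a measure with Haar marginals that avoids alternative (2). We study its normalized entropy deficiency $d(k)$ at scale $e^{-k}$.

In \S\ref{dimension} we show that $\mu$ has almost full dimension when $1\ll k\ll N$. At a scale where entropy has stabilized, the conditional measures along a coarse Lyapunov subgroup do not change as one moves along the corresponding wall. Hence the Levi component of the orbit along the wall is an approximate symmetry of a subset of a flag variety. By \S\ref{symmetries}, either this subset has full dimension, or its symmetries are small in one factor or lie near a few subvarieties. Smallness in one factor contradicts the assumption on the marginals. Proximity to subvarieties produces a relation, by the closing lemma of \S\ref{closing}.

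In \S\ref{haar} we show that, for Haar measure, a small deviation spread over a two-dimensional box costs much more than a linear amount of entropy. In \S\ref{rate} the two facts combine to show that $d(k)$ is, up to small errors, at most half of the deficiency at a bounded multiple of $k$. Iterating this gives the power of $N$.

The invariance of conditional measures along walls is central to the qualitative theory \cite{EK,EL,EL23}. Pigeonholing for stable entropy is a familiar device, used for example in \cite{BLMV,GMSY}. In \S\ref{symmetries} we follow the flattening scheme of Bourgain and Gamburd \cite{BoGa,BdS}. For real groups the product theorem there follows from the work of He and de Saxc\'e \cite{HdS}, and related results for compact groups are in \cite{GMM}. Our closing lemma is in the spirit of \cite{EMV,LMW}.

\section{Notation and preliminaries}\label{prelim}

\subsection{Metrics and reduction theory}
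The letters $c,C$ denote positive constants that depend only on $X$ and $a$ and may change from line to line. Fix a faithful $\Q$-representation of $\GG$, and let $\|g\|$ be the largest norm of the matrices $g_v^{\pm1}$, $v\in S$. Fix a right invariant metric on $G$ that is equivalent to the matrix norm near the identity. Let $B(\rho)$ be the open ball around the identity. We scale the metric so that $B(1)$ lies in the domain of all local coordinates used below. The Lipschitz constant of $f$ is the supremum of $|f(gx)-f(x)|/d(g,e)$. Dimensions are added over the places, so that $H\cap B(\rho)$ has volume $\asymp\rho^{\dim H}$ for an algebraic subgroup $H$.

For $R\ge2$ let $X(R)=\{g\Gamma:\|g\|\le R\}$. By reduction theory \cite{PR},
\begin{equation}\label{cusp}
m(X\setminus X(R))\ll R^{-c}.
\end{equation}
Moreover $B(R^{-C})$ injects into $X$ at each point of $X(R)$, and $\Gamma$ has at most $R^C$ elements of norm at most $R$.

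\subsection{Lyapunov weights}
The Lie algebra of $G$ is a sum of spaces on which $\Ad a(n)$ is a scalar of absolute value $e^{\lambda(n)}$, where $\lambda$ is a linear form on $\R^2$. A \emph{coarse weight} $\chi$ is a ray of nonzero weights, represented by its unit vector, and $U^\chi$ is the corresponding unipotent group. As $a_i$ is proper, each $G_i$ has two non-proportional weights.

For a unit vector $b\in\R^2$, let $U_b$ and $L_b$ be the unipotent and the Levi subgroup given by the weights with $\lambda(b)>0$ and $\lambda(b)=0$ respectively. Put $Q_b=U_{-b}L_b$. We call $b$ a \emph{wall direction} if $\chi(b)=0$ for some $\chi$. Let $n_t=n_t(b)$ be a point of $\Z^2$ nearest to $tb$. For $t\ge0$, conjugation by $a(n_t)$ is bounded on $Q_b$ and expands $U_b$ exponentially.

\subsection{Mixing and polynomials}
By strong approximation and property $(\tau)$, see \cite{Clozel} and \cite[\S9]{BO}, we have for $g\in G_i$
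\begin{equation}\label{mixing}
\Bigl|\int f(gx)f'(x)\,dm_i-\int f\,dm_i\int f'\,dm_i\Bigr|\ll\|f\|_{\Lip}\|f'\|_{\Lip}\|g\|^{-c}.
\end{equation}
The Lipschitz form follows from the usual Sobolev form by smoothing. Consequently $a(n)$ is mixing on $X$ at the rate $e^{-c|n|}$.

Let $P$ be a polynomial of bounded degree and norm one on a connected linear group over $\Q_v$. The Remez inequality (see \cite{KT}) gives
\begin{equation}\label{remez}
\vol\{g:\|g\|\le R,\ |P(g)|\le\sigma\}\ll R^C\sigma^c .
\end{equation}
Let $F$ be a polynomial map of bounded degree with bounded coefficients between such groups. Suppose that a minor of $dF$, of size the dimension of the target, is at least $\sigma$ on a subset $A$ of a fixed compact set. Then the implicit function theorem gives
\begin{equation}\label{image}
\vol F(A)\gg(\sigma\vol A)^C.
\end{equation}

\subsection{Charts and entropy}\label{charts}
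A \emph{system of charts of radius $\rho$} is a partition of a bounded part of $X$ into sets contained in balls $B(\rho)z_*$, such that $B(C\rho)$ injects at each $z_*$ and every ball of radius $\rho$ meets $O(1)$ of the sets. The Voronoi cells of a maximal $\rho$-separated set are an example.

Let $z$ be a random point and write $z=hz_*$ in its chart. For an algebraic subgroup $H<G$, let $[H]_K$ be the random variable that records the chart and the cell of $Hh$ in a partition of $H\backslash G$ into cubes of side $\asymp e^{-K}$. Up to $O(1)$ possibilities, $[H']_K$ determines $[H]_K$ when $H'\subset H$, and the pair $([H]_K,[H']_K)$ determines $[H\cap H']_K$. We use these two rules without comment.

We write $\Hh$ for entropy, $\Ii$ for mutual information, and $\iota(A|B)$ for the conditional information function, whose expectation is $\Hh(A|B)$. Recall that $\iota(A|B)-\iota(A|B,B')$ has $L^1$-norm at most $\Ii(A;B'|B)+O(1)$. The \emph{deficiency} of $z$ along $H$ is
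\[
J_H(K)=\dim H\cdot(K+\log\rho)-\Hh([e]_K\,|\,[H]_K),
\]
and we abbreviate $J_{U^\chi}$ to $J_\chi$.

\section{Large deviations for Haar measure}\label{haar}

\subsection{Multiple mixing}
Exponential mixing of all orders is proved in \cite{BEG}. We need the exponent to be independent of the order, and obtain this by a van der Corput argument as in \cite{Venkatesh}.

\begin{lemma}\label{multiple}
Let $\cS\subset\Z^2$ be finite with mutual distances at least $s$. Let $F_n$, $n\in\cS$, be real functions with $|F_n|\le1$ and Lipschitz constants at most $\Lambda$, where $\Lambda\ge1$. Then
\[
\Bigl|\int\prod_{n\in\cS}F_n(a(n)x)\,dm-\prod_{n\in\cS}\int F_n\,dm\Bigr|\ll|\cS|^2\Lambda e^{-cs}.
\]
\end{lemma}

\begin{proof}
Integrating over one coordinate at a time, we may assume $r=1$. By induction on $|\cS|$, it suffices to choose one $n^*\in\cS$ and to bound the integral by $O(|\cS|\Lambda e^{-cs})$ when $F_{n^*}$ has mean zero and is bounded by $2$.

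Given $\chi$ and $t>0$, take a random $u\in U^\chi$ and put $u_n=a(n)ua(-n)$. We choose the law of $u$ so that $u_n$ is uniform in $U^\chi\cap B(1)$ for some $n$ with $\chi(n)=\chi(n^*)-t+O(1)$. Then $u_n\in B(Ce^{-ct})$ if $\chi(n)\le\chi(n^*)-2t$, and $\|u_n\|\ll e^{Ct}$ if $\chi(n)\le\chi(n^*)$. If $u'$ is an independent copy, \eqref{mixing} gives
\begin{equation}\label{vdc}
\mathbb E\Bigl|\int F_{n^*}(u_{n^*}x)F_{n^*}(u'_{n^*}x)\,dm\Bigr|\ll\Lambda^2e^{-ct}.
\end{equation}
Fix non-proportional coarse weights $\chi,\chi'$.

Suppose first that $\chi$ varies by at most $c_0s$ on $\cS$, for a small constant $c_0$. Then the values of $\chi'$ on $\cS$ are $cs$-separated. Let $n^*$ maximize $\chi'$, and take $u\in U^{\chi'}$ with $t=cs/2$. Replace $x$ by $ux$ and average over $u$. Each factor with $n\ne n^*$ changes by $O(\Lambda e^{-cs})$, and the averaged factor at $n^*$ has $L^2$-norm $O(\Lambda e^{-cs})$ by \eqref{vdc}. This proves the lemma for such $\cS$.

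In general let $n^*$ maximize $\chi$, and take $u\in U^\chi$ with $t=c_1s$ for a small $c_1\le c_0/2$. Put $\cS'=\{n\in\cS:\chi(n)>\chi(n^*)-2t\}$. The factors outside $\cS'$ again change by $O(\Lambda e^{-cs})$. By Cauchy--Schwarz it remains to bound
\[
\mathbb E\int\prod_{n\in\cS'}F_n(u_na(n)x)F_n(u_n'a(n)x)\,dm.
\]
By the first case and \eqref{vdc}, this is $O(\Lambda^2e^{-ct}+|\cS|^2\Lambda e^{Ct-cs})$. For small $c_1$ its square root is $O(|\cS|\Lambda e^{-cs})$.
\end{proof}

\subsection{Small sets force a deficiency}
Fix $C_0$ so large that there are charts of radius $e^{-C_0k}$ on $X(e^{2k})$ for all large $k$.

\begin{lemma}\label{saturation}
There are constants $C_1,C_2$ with the following property. Let $0<\eta\le1$, let $k$ be large, and suppose $m(B(e^{-k})E)\le e^{-\eta k}$. Let $z$ be a random point of $X(e^{2k})$, with charts of radius $\rho\ge e^{-C_0k}$. Let $b$ be a wall direction, $n=n_{C_1k}(b)$ and $K\ge C_2k$. Then
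\[
\eta k\cdot\mathbb P\bigl(a(n)z\in B(e^{-2k})E\bigr)\le\sum_{\chi(b)>0}J_\chi(K)+O(1).
\]
\end{lemma}

\begin{proof}
Put $U=U_b$. We claim that in each plaque $(U\cap B(C\rho))x$ meeting a chart, the proportion of points that $a(n)$ sends into $B(2e^{-2k})E$ is $O(e^{-\eta k})$. Indeed, thicken the plaque by a ball in $Q_b$ of radius $\min(\rho,ce^{-2k})$. The thickened points are sent into $B(3e^{-2k})E$. By mixing, applied to Lipschitz majorants of the two sets, their proportion is $O(e^{-\eta k}+e^{Ck-c|n|})$. This proves the claim if $C_1$ is large.

For large $C_2$ it follows that, for each value of $[U]_K$, the event in the lemma meets $O(e^{-\eta k}(\rho e^K)^{\dim U})$ cells of $[e]_K$. Hence the left side is at most $J_U(K)+O(1)$.

Order the coarse weights $\chi_1,\dots,\chi_q$ of $U$ by angle. The sets $U_j=\prod_{i\ge j}U^{\chi_i}$ are groups, $U^{\chi_j}\subset U_j$, and $U^{\chi_j}\cap U_{j+1}$ is trivial. Thus, up to $O(1)$,
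\[
\Hh([U_{j+1}]_K\,|\,[U_j]_K)\ge\Hh([U_{j+1}]_K\,|\,[U^{\chi_j}]_K)=\Hh([e]_K\,|\,[U^{\chi_j}]_K).
\]
Summing over $j$ gives $J_U\le\sum_jJ_{\chi_j}+O(1)$.
\end{proof}

\subsection{Frequent visits to a small set}
We call $E\subset X$ \emph{$(\eta,k)$-small} if $m(B(e^{-k})E)\le e^{-\eta k}$ and $a(n)E\subset X(e^k)$ for all $|n|\le2C_1k$. Put $E^+=B(e^{-C_3k})E$, where $C_3\ge2$ is so large that $a(n)E^+\subset X(e^{2k})$ for these $n$.

\begin{proposition}\label{LD}
Let $0<\eta\le1$, let $k$ be a large integer, and let $E$ be $(\eta,k)$-small. For every $M\in\mathbb N$ and $\beta>0$, the set of $x$ such that $a(n)x\in E^+$ for a proportion at least $\beta$ of the $n\in[Mk]^2$ has measure at most
\[
2^{M^2}k^2\exp\bigl(-c\eta\sqrt\beta\,Mk\bigr).
\]
\end{proposition}

The square root is what we gain from the rank being two.

\begin{proof}
For such an $x$, some coset of $k\Z^2$ contains at least $\beta M^2$ of the visits. By a union bound it suffices to show, for $k$-separated $\cS\neq\emptyset$, that the set $\Xi=\bigcap_{n\in\cS}a(-n)E^+$ satisfies
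\begin{equation}\label{LDgoal}
I:=-\log m(\Xi)\gg\eta k\sqrt{|\cS|}.
\end{equation}
Let $\phi=e^I1_\Xi$ and $\nu=\phi\,m$.

Fix $\chi$. By a \emph{ball} we mean a conjugate under $a(\Z^2)$ of $U^\chi\cap B(\sigma)$ with $\sigma\le1$. For a ball $D$, let $\phi_D(x)$ be the average of $\phi(ux)$ over $u\in D$, and put $e(D)=\int\log\phi_D\,d\nu\le I$. We claim that
\begin{equation}\label{monotone}
-O(1)\le e(D')\le e(D)+O(1)\qquad\text{for balls }D\subset D'.
\end{equation}
Let $g=\phi/\phi_D$, and let $D_0$ be the ball with half the radius of $D$. Since $\phi_D(ux)\gg\phi_{D_0}(x)$ for $u\in D_0$, we have $g_{D_0}\ll1$. Covering $D'$ by translates of $D_0$ gives $g_{D'}\ll1$. Therefore
\[
\int\frac{d\nu}{\phi_D}=\int g\,dm\ll1,\qquad\int\frac{\phi_{D'}}{\phi_D}\,d\nu=\int\phi\,g_{D'}\,dm\ll1,
\]
and \eqref{monotone} follows from Jensen's inequality.

Let $n\in\cS$, let $b$ be a wall direction, and put $n'=n-n_{C_1k}(b)$. Apply Lemma~\ref{saturation} to $z=a(n')x$, where $x$ has law $\nu$, with $\rho=e^{-C_0k}$ and $K=C_2k$. We find $\chi$ with $\chi(b)>0$ and $J_\chi\gg\eta k$. Let $D$ and $D'$ be the conjugates by $a(-n')$ of the balls of radii $Ce^{-K}$ and $\rho$ in $U^\chi$. Then
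\begin{equation}\label{Jbound}
J_\chi\le e(D)-e(D')+O(1).
\end{equation}
To see this, condition further on the exact piece of $U^\chi$-plaque in the chart, which only lowers entropy. The conditional measure has density proportional to $\phi$, and the cell of $z$ in it lies in the ball of radius $Ce^{-K}$. Each ball of radius $\rho$ meets $O(1)$ pieces. So, by Fubini, the ratio of the mass of that ball to the mass of the piece of $z$ has bounded expectation. Jensen's inequality now gives \eqref{Jbound}.

Say that $n$ is \emph{$\chi$-deficient} if $e(D)-e(D')\gg\eta k$ for such a pair of balls. Choosing $b$ arbitrarily, and then choosing it in the kernel of the resulting weight, we see that each $n\in\cS$ is deficient for two non-proportional coarse weights.

Consider $\chi$-deficient points whose values of $\chi$ are $Ck$-separated. Their pairs of balls form one nested chain, so by \eqref{monotone} there are $O(I/\eta k)$ of them. Thus the $\chi$-deficient points lie in $O(I/\eta k)$ strips of width $O(k)$ parallel to $\ker\chi$. Two transversal strips share $O(1)$ points of $\cS$. Hence $|\cS|\ll(I/\eta k)^2$, which is \eqref{LDgoal}.
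\end{proof}

\section{Approximate symmetries of subsets of flag varieties}\label{symmetries}

In this section $\sL=\prod_j\sL_j$, where $\sL_j$ is the group of $\Q_{v_j}$-points of an adjoint $\Q_{v_j}$-simple group. Put $D=\dim\sL$ and fix a compact set $\Omega\subset\sL$. We view $\sL_j$ inside the simple algebra $M_j$ that it spans in the adjoint representation, and write $\pr_j$ for the projections. A \emph{slab of width $\sigma$} is a set $\{y\in\sL:|\lambda(y)|\le\sigma\}$, where $\lambda$ is a linear form of norm one on $\bigoplus_{v_j=v}M_j$ for some place $v$. We write $A_\delta$ for the $\delta$-neighborhood of $A$, and $|A|_\delta$ for its volume.

\subsection{A product theorem}

\begin{proposition}\label{product}
For every $\eta>0$ there are $c>0$ and $q\in\mathbb N$ such that the following holds for small $\delta$. Let $H\subset\Omega$ be symmetric with $e\in H$. Suppose that $|\pr_jH|_\delta\ge\delta^c$ for all $j$, and that $H$ lies in no slab of width $\delta^c$. Then $|H^q|_\delta\ge\delta^\eta$.
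\end{proposition}

\begin{proof}
It suffices to take a sequence of sets with $\delta\to0$ and $c\to0$, and to find one $q$ that works along a subsequence. Write $A\gtrsim B$ for $A\ge\delta^{o(1)}B$. Let $R_q\subset\bigoplus M_j$ be the set of signed sums of at most $q$ elements of $H^q$. We increase $q$ boundedly many times.

\emph{Step 1: $\pr_jR_q$ is $O(\delta)$-dense in a ball $\mathbf B\subset M_j$ around $0$ of radius $\gtrsim1$.}
No nonzero linear form is constant on $\sL_j$, so the sum of $\dim M_j$ elements is a dominant map to $M_j$. By \eqref{remez} and \eqref{image}, $|\pr_jR_q|_\delta\gtrsim1$. Let $x,y$ be independent and uniform in $(\pr_jR_q)_\delta$.

At a frequency $\xi$, the bilinear form $\xi(xy)$ has a coefficient of size $\asymp|\xi|$. Plancherel's theorem in the two corresponding coordinates shows that the Fourier transform of the law of $xy$ is $\lesssim|\xi|^{-1/2}$. Hence a sum of boundedly many independent copies of $xy-x'y'$ has a density with Lipschitz constant $\lesssim1$. This density is positive definite with bounded support, so it is $\gg1$ at $0$. It is therefore positive on a ball of radius $\gtrsim1$.

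\emph{Step 2: for $j\ne j'$ there is $w\in R_q$ with $|\pr_jw|\le\delta^{1/2}$ and $|\pr_{j'}w|\gtrsim1$.}
Suppose not. Then along a subsequence there is $\Delta=\delta^{c'}$, with $0<c'\le1/2$, such that $|\pr_jw|\le\delta^{1/2}$ implies $|\pr_{j'}w|\le\Delta$ for all the elements $w$ used below. For $x\in\mathbf B$ choose $w_x$ with $\pr_jw_x=x+O(\delta)$, and put $f(x)=\pr_{j'}w_x$. The map $f$ is bounded, additive up to $O(\Delta)$, and $O(\Delta)$ on the ball of radius $\delta$.

We claim that $f=F+O(\Delta^{1/2})$, where $F$ is linear if $v_j=v_{j'}$ and zero otherwise. It suffices to check this on a coordinate axis, which is a disc of radius $|x_0|$ in $\Q_{v_j}$.
\begin{itemize}
\item If both places are real, then $f(2^{-i}x_0)=2^{-i}f(x_0)+O(\Delta)$. Use binary expansions of length $O(\log(1/\delta))$.
\item If only $v_{j'}$ is real, then $f(2^ix)=2^if(x)+O(2^i\Delta)$ for all $i$. As $f$ is bounded, $f=O(\Delta)$.
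\item If $v_{j'}=p$, the ultrametric inequality gives $f(nx)=nf(x)+O(\Delta)$ whenever $x,\dots,nx$ lie in the disc. For $v_j=p$, use that the multiples of $x_0$ are dense. For $v_j=\infty$, write $x=n(x/n)$ with $n$ large. For a prime $v_j\ne p$, take $n$ to be a large power of $v_j$.
\end{itemize}
This proves the claim.

Suppose $\|F\|\le\delta^{c''}$ for some fixed $c''>0$. Split $H$ into $\lesssim1$ pieces whose differences project into $\mathbf B$. Each piece has a projection to $\sL_{j'}$ of diameter at most a fixed positive power of $\delta$, which contradicts $|\pr_{j'}H|_\delta\gtrsim1$. So we may assume $\|F\|\gtrsim1$. Choose $x$ with $x\pr_j\Omega\subset\mathbf B$ and $|F(x)|\gtrsim1$. Applying the claim to $w_xh$ gives
\[
F(x\pr_jh)-F(x)\pr_{j'}h=O(\Delta^{1/2})\qquad\text{for all }h\in H.
\]
Thus $H$ lies in a slab of width $\lesssim\Delta^{1/2}$, again a contradiction.

\emph{Step 3: isolating a factor.}
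Fix $j$, and put $\rho=\delta^{c_0}$ with $c_0>0$ small. For $y$ near the identity, write $|y_i|$ for the norm of $\log\pr_iy$. Cover $\Omega$ by $O(\rho^{-D})$ balls of radius $\rho$. By pigeonholing there is $y\in H^2$ within $O(\rho)$ of the identity with $|y_j|\gtrsim\rho^D$.

For $j'\ne j$, Step 2 gives $w$ with $|\pr_{j'}w|\le\delta^{1/2}$ and $|\pr_jw|\gtrsim1$. By irreducibility and \eqref{remez}, there is $h\in H$ with $|\pr_j(wh)\log y_j|\gtrsim|y_j|$. Write $wh=\sum\pm h_\nu$ and set $y'=\prod h_\nu y^{\pm1}h_\nu^{-1}$. In each factor $i$,
\[
\log y_i'=\pr_i(wh)\log y_i+O(|y_i|^2).
\]
So $|y_j'|\gtrsim|y_j|$ and $|y'_{j'}|\ll\rho|y_{j'}|$, while $|y_i'|\ll|y_i|$ for all $i$. After $O(1/c_0)$ such steps we have $y\in H^q$ with $\rho^{D+1}\le|y_j|\ll\rho$ and $|y_i|\le\delta$ for all $i\ne j$.

\emph{Step 4.}
Consider the map $(h_1,\dots,h_D)\mapsto\prod h_\nu y_jh_\nu^{-1}$ from $\sL_j^D$ to $\sL_j$. The Lie algebra of $\sL_j$ is simple, so some maximal minor of the differential is a polynomial of norm $\gg|y_j|^D$. By \eqref{remez} and \eqref{image}, the image of $((\pr_jH)_\delta)^D$ has volume at least $\rho^C$, with $C$ independent of $c_0$. Every point of this image, viewed in $\sL$, is within $O(\delta)$ of a bounded power of $H$. Multiplying over $j$ gives $|H^q|_\delta\ge\rho^{C}$, and we take $c_0<\eta/C$.
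\end{proof}

\subsection{Symmetry sets}
For a measure $\sigma$ on $\sL$, let $\|\sigma\|_\delta$ be the $L^2$-norm of its density after smoothing at scale $\delta$. We use the Balog--Szemer\'edi--Gowers theorem in the following form. It is \cite[Thm.~6.10]{Tao} applied to dyadic level sets, as in the proof of \cite[Lemma~2.5]{BdS}.

\begin{lemma}\label{BSG}
Let $\sigma$ be a symmetric probability measure on a fixed compact subset of $\sL$. Suppose $\|\sigma*\sigma\|_\delta\ge K^{-1}\|\sigma\|_\delta$ with $K\ge\log(1/\delta)$. Then there is a symmetric set $H\ni e$ in a fixed compact set such that $H^2$ is covered by $K^C$ translates of $H$, $|H|_\delta\le K^C\|\sigma\|_\delta^{-2}$, and $\sigma((xH)_{C\delta})\ge K^{-C}$ for some $x$.
\end{lemma}

Let $\cF$ be the quotient of $\sL$ on the left by a parabolic subgroup. For $A\subset\cF$ put
\[
\Sym_\varepsilon(A)=\{y\in\Omega:\vol(A_\delta\cap A_\delta y)\ge\delta^\varepsilon|A|_\delta\}.
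\]

\begin{proposition}\label{sym}
For $\eta,\theta>0$ there are $c,\varepsilon\in(0,1)$ such that the following holds for small $\delta$. If $|A|_\delta\le\delta^\eta$, then $\Sym_\varepsilon(A)$ is covered by sets $\pr_j^{-1}(B_j)$ with $|B_j|_\delta\le\delta^\varepsilon$, together with at most $\delta^{-\theta c}$ slabs of width $\delta^c$.
\end{proposition}

\begin{proof}
Let $c_1,q$ be given by Proposition~\ref{product} for $\eta/4$, and put $c=c_1/2$. We then choose $M$ large and $\varepsilon$ small.

Consider two kinds of test sets $T$. The first are preimages of $\delta$-cubes of $\sL_j$, with cost $\beta_T=\delta^{\dim\sL_j-2\varepsilon}$. The second are slabs of width $\delta^c/2$ from a fine finite net, with cost $\beta_T=\delta^{\theta c/2}$. Apply the minimax theorem on a $\delta$-net of $\Sym_\varepsilon(A)$. One possibility is that there are weights $\omega_T\ge0$ with $\sum\omega_T\beta_T\le1$ and $\sum\omega_T1_T\ge1$ on the net. In that case choose each $T$ independently with probability $\min(1,\omega_T\log^2\delta)$. With positive probability the chosen sets cover the net at total cost $O(\log^2\delta)$, and slight enlargements of them give the required cover.

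Otherwise there is a probability measure $\nu$ on $\Sym_\varepsilon(A)$ with $\nu(T)\le\beta_T$ for all $T$. At the cost of a constant factor we may assume that $\nu$ lives on a ball of radius $\ll2^{-M}$. Let $\sigma_0=\check\nu*\nu$ and $\sigma_{i+1}=\sigma_i*\sigma_i$. For $i\le M$ these measures live in a fixed compact set.

Since $1\ll\|\sigma_i\|_\delta\ll\delta^{-D/2}$, Lemma~\ref{BSG} applies to some $\sigma=\sigma_i$, $i<M$, with $K=\delta^{-D/M}$. As $\sigma$ is an average of left translates of $\nu$, some $(x'H)_{C\delta}$ has $\nu$-measure at least $\delta^{O(1/M)}$. For large $M$ and small $\varepsilon$, the bounds on $\nu(T)$ show that $H$ satisfies the hypotheses of Proposition~\ref{product} with exponent $c_1$. Hence $\delta^{\eta/4}\le|H^q|_\delta\ll K^{Cq}|H|_\delta$. For large $M$ this gives $\|\sigma\|_\delta\le\delta^{-\eta/4}$.

Let $\varpi$ be the unitary representation of $\sL$ on $L^2(\cF)$, and $\phi=1_{A_\delta}$. The choice of $\nu$ gives $\langle\varpi(\nu)\phi,\phi\rangle\gg\delta^\varepsilon|A|_\delta$. By the spectral theorem,
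\[
\langle\varpi(\sigma)\phi,\phi\rangle\gg\delta^{2^{M+1}\varepsilon}|A|_\delta.
\]
On the other hand, the function $y\mapsto\vol(A_{C\delta}\cap A_{C\delta}y)$ is $O(|A|_\delta)$, and its integral over a compact set is $O(|A|_\delta^2)$. By Cauchy--Schwarz,
\[
\langle\varpi(\sigma)\phi,\phi\rangle\ll\|\sigma\|_\delta|A|_\delta^{3/2}\le\delta^{\eta/4}|A|_\delta.
\]
For small $\varepsilon$ the two estimates are incompatible.
\end{proof}

\section{A closing lemma}\label{closing}

Fix a degree $D_0$, large enough for the polynomials that appear in \S\ref{dimension}.

\begin{definition}
A set $Y\subset X$ is \emph{$(\theta,k)$-special} if there is a list of at most $e^{\theta k}$ polynomials of degree at most $D_0$ and norm one, each on some $\GG(\Q_v)$, such that every point of $Y$ is $g\Gamma$ with $\|g\|\le e^{\theta k}$ and $|P(g_v)|\le e^{-k}$ for some $P$ in the list. A set is \emph{$(\theta,k)$-negligible} if it lies in $\bigcup_i\pi_i^{-1}(B_i)$ with $m_i(B(e^{-Ck})B_i)\le e^{-\theta k}$.
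\end{definition}

\begin{proposition}\label{closing lemma}
There are constants $d_0,C$ with the following property. For $0<\theta<1\le\Lambda$ there are $\theta',\lambda_1,\dots,\lambda_{d_0}\in(0,1)$ such that, for large $k$, every $(\theta',k)$-special set $Y$ is contained in $\cN\cup\bigcup_d(Y_d'\cup Y_d'')$, where with $\ell_d=\lambda_dk$:
\begin{enumerate}
\item $\cN$ is $(\theta',k)$-negligible;
\item $Y_d'\cap a(-n)Y_d'=\emptyset$ for $\theta\ell_d\le|n|\le\ell_d$;
\item each $z\in Y_d''$ has a relation $\Phi$ such that $n\cdot\Phi$ has complexity at most $e^{C\ell_d}$ whenever $|n|\le\Lambda\ell_d$ and $a(n)z\in Y_d''$.
\end{enumerate}
\end{proposition}

We first dispose of orbits that follow a proper subgroup in a single factor.

\begin{lemma}\label{one factor}
Let $\HH<\GG_i$ be a proper $\Q$-subgroup, $\gamma_0\in\Gamma_i$ and $R\ge2$. Let $B$ be the set of points $g\Gamma_i$ such that $a_i(n)g=g'\gamma$ with $\|g\|,\|g'\|\le R$ and $\gamma\in\Gamma_i\cap\gamma_0\HH$. Then $m_i(B(e^{-C|n|})B)\ll R^Ce^{-c|n|}$, uniformly in $\HH$ and $\gamma_0$.
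\end{lemma}

\begin{proof}
The group $\HH$ lies in the zero set of a nonzero polynomial of bounded degree. Indeed, if its Lie algebra is not an ideal, use that $\HH$ normalizes it. Otherwise $\HH$ has finite image in a simple adjoint quotient over $\mathbb C$. By Jordan's theorem this image lies in boundedly many cosets of the centralizer of a nontrivial element.

So the real components of $(g,g')$ annihilate a polynomial $P(\gamma_0^{-1}g'^{-1}a_i(n)g)$ of bounded degree, which we rescale to have norm one. By \eqref{remez}, the $\sigma$-neighborhood of the resulting subset of $X_i\times X_i$ has measure $O(R^C\sigma^c)$. Cover it by $(R/\sigma)^C$ products of balls and apply \eqref{mixing}. The set of $x$ for which $(x,a_i(n)x)$ lies in this neighborhood has measure $O(R^C\sigma^c+(R/\sigma)^Ce^{-c|n|})$. Take $\sigma=e^{-c'|n|}$ with $c'$ small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{closing lemma}]
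We treat each place $v$ separately and relabel the indices at the end. Let $\mathcal E$ be the dual of the space of polynomials of degree at most $D_0$ on $\GG$, over $\Q_v$. Let $e(g)\in\mathcal E$ be evaluation at $g_v$. The group $G$ acts on both sides, with $g_1e(g)g_2=e(g_1gg_2)$.

Put $d_1=\dim\mathcal E-1$ and $\sigma_d=3^{d-d_1}/2$. Choose $\lambda_1,\dots,\lambda_{d_1},\theta'$ successively. We require $\Lambda\lambda_1$ to be much smaller than $\sigma_1$, each $\Lambda\lambda_{d+1}$ to be much smaller than $\theta\lambda_d$, and $\theta'$ to be much smaller than $\theta\lambda_{d_1}$. Put $R=e^{\theta'k}$.

\emph{Lists of subspaces.}
We define lists $\cW_d$ of $d$-dimensional subspaces of $\mathcal E$ by descending induction. The list $\cW_{d_1}$ consists of the kernels of the given polynomials. Consider $W,W'\in\cW_d$, $|n|\le\Lambda\ell_d$, and $\gamma\in\Gamma$ with $\|\gamma\|\le e^{C\Lambda\ell_d}$. Suppose some unit vector of $W$ has distance more than $e^{-\sigma_dk/2}$ from $a(-n)W'\gamma$. Then there is a linear form of norm one that vanishes on $a(-n)W'\gamma$ and has norm $\gg e^{-\sigma_dk/2}$ on $W$. We put its kernel in $W$ into $\cW_{d-1}$. By our choice of parameters, $\log|\cW_d|$ is much smaller than $\theta\ell_d$.

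For $z\in Y$, let $d(z)$ be the least $d$ for which there are a lift $g_z$ of norm at most $R$ and $W_z\in\cW_d$ with $\operatorname{dist}(e(g_z),W_z)\le e^{-\sigma_dk}$. Since $\|e(g)\|\gg1$, we have $d(z)\ge1$. Let $Y_d$ be the set where $d(z)=d$, and drop the index $d$ from $\ell_d$ and $\sigma_d$.

Suppose that $z$ and $z'=a(n)z$ lie in $Y_d$, with $|n|\le\Lambda\ell$. Put $\gamma=g_{z'}^{-1}a(n)g_z$. Then $e(g_z)$ is within $e^{-\sigma k+C\Lambda\ell}$ of both $W_z$ and $a(-n)W_{z'}\gamma$. By the minimality of $d$,
\begin{equation}\label{transport}
W_z\ \text{ is within }\ e^{-\sigma k/2}\ \text{ of }\ a(-n)W_{z'}\gamma.
\end{equation}

\emph{Approximate stabilizers.}
For $W=W_z$, let $\HH_1(W)$ be the Zariski closure of the group generated by the $\beta\in\Gamma$ with $\|\beta\|\le e^{C'\ell}$ and $W\beta$ within $e^{-\sigma k/3}$ of $W$. Define $\HH_2(W)\supset\HH_1(W)$ in the same way with the bounds $e^{3C'\Lambda\ell}$ and $e^{-\sigma k/4}$. Here $C'$ is a large constant.

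We claim $\HH_2(W)\neq\GG$. Otherwise, words of bounded length in the generators contain a basis of the $\Q$-algebra spanned by all right translations of $\mathcal E$. Their entries are $S$-integers with bounded denominators and of norm at most $e^{C\Lambda\ell}$. By the product formula, the unit ball of this algebra over $\Q_v$ consists of combinations of them with coefficients at most $e^{C\Lambda\ell}$. So it preserves $W$ up to $e^{-\sigma k/5}$. But $e(g_z)$ is close to $W$, and it generates $\mathcal E$ with coefficients at most $R^C$. Then every unit vector is close to $W$, which is absurd.

Let $Y_d''$ consist of those $z\in Y_d$ for which $\HH_1(W_z)$ projects onto every $\GG_i$. Let $\cN$ consist of those $z\in Y_d\setminus Y_d''$, for any $d$, such that $a(n)z\in Y_d$ for some $n$ with $\theta\ell_d\le|n|\le\ell_d$. Put $Y_d'=Y_d\setminus(Y_d''\cup\cN)$. Then (2) holds.

To prove (1), fix $d$, $n$, $W_z$ and $W_{z'}$. By \eqref{transport}, any two of the resulting elements $\gamma,\gamma_0$ satisfy $\gamma^{-1}\gamma_0\in\HH_1(W_z)$. This group has a proper projection to some $\GG_i$, so Lemma~\ref{one factor} applies. The total measure is $O(|\cW_d|^2\ell^2R^Ce^{-c\theta\ell})$, which is much smaller than $e^{-\theta'k}$.

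To prove (3), let $z\in Y_d''$. The Lie algebra of $\HH_2(W_z)$ is proper and projects onto each $\fg_i$. By Goursat's lemma, its projection to some $\fg_i\oplus\fg_j$ is the graph of a $\Q$-isomorphism $\psi$. Thus $\psi\Ad(\beta_i)\psi^{-1}=\Ad(\beta_j)$ for all $\beta\in\HH_2(W_z)$. Let $\Phi$ be the relation defined by $\psi$ and $g_z$.

Suppose $z'=a(n)z\in Y_d''$ with $|n|\le\Lambda\ell$. By \eqref{transport}, $\gamma^{-1}\HH_1(W_{z'})\gamma\subset\HH_2(W_z)$. So $\psi'=\Ad(\gamma_j)\psi\Ad(\gamma_i)^{-1}$ intertwines the two projections of $\HH_1(W_{z'})$. This group projects onto $\GG_i$. Hence words of bounded length in its generators span the algebra generated by $\Ad\GG_i$, and conjugation by $\psi'$ has height at most $e^{C\ell}$ on that algebra. The algebra contains $\operatorname{ad}\fg_i$, so $\psi'$ itself has height at most $e^{C\ell}$. Finally, $n\cdot\Phi$ is the relation defined by $\psi'$ and $g_{z'}$. This gives (3).
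\end{proof}

\section{Measures with large marginals have almost full dimension}\label{dimension}

\begin{theorem}\label{full dimension}
Let $\tau,\beta>0$ and $0<\eta\le1$. There are $M\in\mathbb N$ and $\varepsilon>0$ such that the following holds for all large integers $k$. Let $\nu$ be a probability measure on $X$ with $\pi_{i*}\nu\le e^{\varepsilon k}m_i$ for all $i$. Suppose that for $\nu$-a.e.\ $x$, no point $a(n)x$ with $|n|\le3Mk$ is $(\tau,\ell)$-algebraic for an integer $\ell\in[k,Mk]$. Then every $(\eta,k)$-small set $E$ satisfies
\[
\frac1{(Mk)^2}\sum_{n\in[Mk]^2}\nu(a(-n)E)\le\beta.
\]
\end{theorem}

\subsection{Choice of a scale}\label{scale}
Suppose the theorem fails. Take a sequence of counterexamples with $M\to\infty$, $\varepsilon\to0$, and scale $k_0\ge2^{M^2}$. All asymptotic notation in this section refers to this sequence, and \emph{with high probability} means with probability $1-o(1)$.

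By \eqref{cusp} there is $R=e^{o(k_0)}$ such that, with high probability, $a(n)x\in X(R)$ for all $|n|\le3Mk_0$. We condition $\nu$ on this event. Let $\mu$ be the average of $\nu$ over $[Mk_0]^2$, and let $z$ have law $\mu$. Then $\mu(E)\ge\beta-o(1)$ and $\pi_{i*}\mu\le e^{o(k_0)}m_i$. The total variation distance between $a(n)\mu$ and $\mu$ is $O(|n|/Mk_0)$.

Fix charts of radius $\rho=R^{-C}$ on $X(R)$. There are $e^{o(k_0)}$ of them. Lift their centers to elements of norm at most $R$. This gives a lift $g(z)$ of each point, and a cocycle
\[
\gamma(n,z)=g(a(n)z)^{-1}a(n)g(z)\in\Gamma,
\]
which takes at most $e^{C|n|+o(k_0)}$ values.

Let $b$ range over the wall directions and one direction in each open Weyl chamber. Put $H_b(t)=\Hh(\gamma(n_t(b),z))$. The cocycle identity and almost invariance give $H_b(2t)\le2H_b(t)+o(k_0)$ for $k_0\le t\le M^{1/3}k_0$. So $H_b(t)/t$ is bounded and, up to summable errors tending to zero, decreasing along $t=2^ik_0$. By pigeonholing there is $k=2^ik_0$, with $k/k_0\to\infty$ and $k\le M^{1/4}k_0$, such that
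\begin{equation}\label{stable}
H_b(2^jk)=2^jH_b(k)+o(k)\qquad\text{for all our $b$ and every fixed }j\ge0.
\end{equation}
The same holds with $k$ replaced by any fixed $2^jk$.

\subsection{Past and future are almost independent}

\begin{lemma}\label{independence}
If $K=O(k)$, then $\Ii([Q_b]_K;[U_b]_K)=o(k)$.
\end{lemma}

\begin{proof}
Let $t=2^jk$ be large compared with $K$, and put $n=n_t(b)$. Suppose $z,z'$ have the same chart and $\gamma(n,z)=\gamma(n,z')$. Write $g(z')g(z)^{-1}=qu$ with $q\in Q_b$ and $u\in U_b$. Its conjugate by $a(n)$ is $g(a(n)z')g(a(n)z)^{-1}$, which has norm $e^{o(k)}$. Hence $u\in B(e^{-K})$. So the chart and $\gamma(n,z)$ determine $[Q_b]_K$ up to $O(1)$ possibilities.

If also $[U_b]_K(z)=[U_b]_K(z')$, then $g(z')=u'wg(z)$ with $u'\in U_b$ and $w\in Q_b\cap B(Ce^{-K})$. Conjugation by $a(n)$ keeps $w$ of this size. So $[U_b]_K(z)$, $\gamma(n,z)$ and the chart of $a(n)z$ determine $[U_b]_K(a(n)z)$ up to $O(1)$ possibilities.

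Let $p$ be a fixed power of $2$. The second observation, the chain rule and almost invariance give
\[
H_b(pt)-CK\le\Hh(\gamma(pn,z)\,|\,[U_b]_K)+o(k)\le p\,\Hh(\gamma(n,z)\,|\,[U_b]_K)+o(k).
\]
By \eqref{stable}, $\Ii(\gamma(n,z);[U_b]_K)\le CK/p+o(k)$. Since $p$ is arbitrary, the first observation finishes the proof.
\end{proof}

\subsection{Special sets have small measure}
We use twice the following remark. A set of integers with no difference in $[\theta\ell,\ell]$, where $\theta\ell\ge1$, has density $O(\theta)$ in every interval of length at least $\ell$.

\begin{lemma}\label{special small}
For $\theta_1>0$ there is $\theta_2>0$ such that, for every fixed $\lambda>0$, every $(\theta_2,\lambda k)$-special set has $\mu$-measure at most $\theta_1+o(1)$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{closing lemma} at scale $\lambda k$, with $\theta$ small and $\Lambda$ large in terms of $\theta_1$ and $\tau$, and put $\theta_2=\theta'$. The bound on the marginals gives $\mu(\cN)=o(1)$. Averaging along a coordinate axis gives $\mu(Y_d')\ll\theta$. So if the lemma fails, some $Y_d''$ has measure at least $\theta_3=\theta_1/(2d_0)$.

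Put $\ell=\ell_d$. With positive probability, $z$ visits $Y_d''$ at a proportion at least $\theta_3/2$ of the points of a square of side $\Lambda\ell/2$. The convex hull of these points contains a disc of integer radius $\ell_*\gg\theta_3\Lambda\ell$ centered at a point $n_*\in\Z^2$. By part (3) of the proposition, one relation has complexity at most $e^{C\ell}$ at all of the visits.

Up to a bounded error, $\log\|n\cdot\Phi\|$ is a maximum of affine functions of $n$. So the complexity is $O(e^{C\ell})$ on the whole disc. For large $\Lambda$, the point $a(n_*)z$ is therefore $(\tau,\ell_*)$-algebraic. Since $\ell_*\asymp k$, this contradicts the hypothesis on $\nu$.
\end{proof}

\subsection{Full entropy along coarse Lyapunov subgroups}

\begin{proposition}\label{full entropy}
For every coarse weight $\chi$ we have $J_\chi(k)=o(k)$.
\end{proposition}

\begin{proof}
Let $b$ be a wall direction with $\chi(b)=0$. Let $b'$ be our direction in the adjacent chamber on which $\chi>0$. Put
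\[
U=U_b,\quad L=L_b,\quad Q=Q_b,\quad Q^+=UL,\quad P=Q_{b'},\quad P_L=P\cap L.
\]
Then $P=U_{-b}P_L\subset Q$, $U_{b'}\subset Q^+$ and $U_{b'}\cap Q=U^\chi$. The flag variety $\cF=P_L\backslash L$ has dimension $d_\chi=\dim U^\chi$. The group $L$ acts on it through a group $\sL$ as in \S\ref{symmetries}, namely the product of the adjoint simple factors that meet $U^\chi$. Each $\sL_j$ comes from a single $G_i$.

Write $l\mapsto\bar l$ for the map $L\to\sL$. The elements $\bar a(n_t)$ are bounded, since $n_t$ stays near the wall. For $h\in B(1)$ define $l(h)\in L$ by $h\in U\,l(h)\,U_{-b}$. Note that $l(gh)=g\,l(h)$ for small $g\in L$. Put $\delta=e^{-k}$.

\emph{Step 1: three information functions.}
Let $T\ge k$ be a fixed multiple of $k$. Write $\approx$ for equality up to $o(k)$ in $L^1$. Given $[Q]_k$ and $[Q^+]_k$, the variables $[P]_k$ and $[UP_L]_k$ determine each other up to $O(1)$ possibilities. Lemma~\ref{independence}, first for $b'$ and then twice for $b$, gives
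\begin{align*}
\iota([P]_k\,|\,[Q]_k)&\approx\iota([P]_k\,|\,[Q]_k,[Q^+]_T)\approx\iota([UP_L]_k\,|\,[Q^+]_T)\\
&\approx\iota([UP_L]_k\,|\,[Q]_T,[Q^+]_T)\approx\iota([P]_k\,|\,[L]_T).
\end{align*}
Taking $T=k$ shows that all of these are $\approx s(z):=\iota([UP_L]_k\,|\,[Q^+]_k)$.

We will show that $s\ge(d_\chi-o(1))k$ with high probability. This suffices, because by Lemma~\ref{independence} for $b'$,
\[
\Hh([e]_k\,|\,[U^\chi]_k)\ge\Hh([P]_k\,|\,[U_{b'}]_k,[Q]_k)-O(1)\ge\Hh([P]_k\,|\,[Q]_k)-o(k).
\]
So suppose that $\mu\{s\le(d_\chi-\eta_0)k\}\ge\theta_0$ along a subsequence, with fixed $\eta_0,\theta_0>0$.

\emph{Step 2: straightening.}
We claim that there are a set $\cZ$ of $e^{o(k)}$ points, and increasing sets $A_\sigma\subset\cF$ covered by $e^{\sigma+o(k)}$ balls of radius $\delta$, such that with high probability
\begin{equation}\label{straight}
z=hz_*\quad\text{with}\quad z_*\in\cZ,\quad h\in B(C\rho),\quad P_L\,l(h)\in A_{\lceil s(z)\rceil}.
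\end{equation}
Let $\mathbf u=([U]_k,[UP_L]_k,[Q^+]_k)$ and $\mathbf f=[Q]_k$. Then $s$ is a function of $\mathbf u$, and $\Ii(\mathbf u;\mathbf f)=o(k)$. For a sequence $\omega=o(k)$ tending to infinity, call a pair of values $(u,f)$ \emph{good} if $\mathbb P(u,f)\le e^\omega\mathbb P(u)\mathbb P(f)$ and some point with these values has $\iota([P]_k|[Q]_k)\le s(u)+\omega$. For a suitable $\omega$, the pair $(\mathbf u,\mathbf f)$ is good with high probability.

So, with high probability over $u$, the values $f$ that are good for $u$ have probability at least $e^{-\omega}/2$. Sample about $e^{2\omega}$ values of $\mathbf f$ independently. We obtain a fixed list that, with high probability, contains a good partner for $\mathbf u$.

For each $f$ in the list choose $q_f\in U\cap B(C\rho)$ with $Qq_f$ within $O(\delta)$ of the cell $f$. Put $q_fz_0$ in $\cZ$, where $z_0$ is the center of the chart of $f$. Let $A_\sigma$ consist of the points $P_Ll$, with $l$ near the identity, such that for some $f$ in the list, $Plq_f$ is within $O(\delta)$ of a $[P]_k$-cell of conditional probability at least $e^{-\sigma-\omega}$ given $f$.

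Let $z=h'z_0$ have a good partner $f$, and put $h=h'q_f^{-1}$. The point where $Uh'$ meets $Qq_f$ has the form $l(h)vq_f$ with $v\in U_{-b}$, so its $P$-coset is $Pl(h)q_f$. This point is within $O(\delta)$ of the point in the definition of goodness. This proves \eqref{straight}.

\emph{Step 3: moving along the wall.}
Put $T_1=cT$, with $c$ so small that $a(n_t)$ expands by at most $e^{T/2}$ for $0\le t\le T_1$, and assume $T\ge2k$. Fix such an integer $t$. With high probability, uniformly in $t$, both $z$ and $z_t=a(n_t)z$ satisfy \eqref{straight}, and $\iota([P]_k|[L]_T)(z)\ge s(z)-o(k)$. Label such a point $z$ by $\lceil s(z)\rceil$, $\lceil s(z_t)\rceil$ and the two centers in \eqref{straight}.

There are $e^{o(k)}$ labels, apart from a set of probability $o(1)$. So, with high probability, the points $z'$ with the same value of $[L]_T$ and the same label as $z$ have conditional probability at least $e^{-o(k)}$. They therefore meet at least $e^{s(z)-o(k)}$ cells of $[P]_k$. Write each of them as $z'=wgz$ with $g\in L\cap B(C\rho)$ and $w\in B(Ce^{-T})$. The points $P_Lg$ form a set $Z\subset\cF$ with
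\[
|Z|_\delta\ge e^{s(z)-o(k)}\delta^{d_\chi}.
\]
Let $h_0$ and $h_t$ be given by \eqref{straight} for $z$ and $z_t$. We have $a(n_t)z'=w_t\,a(n_t)g\,a(-n_t)\,z_t$ with $w_t\in B(C\delta)$, and $a(n_t)\in P_L$. Applying \eqref{straight} to $z'$ and to $a(n_t)z'$ gives
\begin{equation}\label{two inclusions}
Z\,l(h_0)\subset(A_{\lceil s(z)\rceil})_{C\delta},\qquad Z\,a(-n_t)\,l(h_t)\subset(A_{\lceil s(z_t)\rceil})_{C\delta}.
\end{equation}
In particular $s(z)\le s(z_t)+o(k)$ with high probability. The two functions have almost the same distribution, so in fact $|s(z)-s(z_t)|=o(k)$ with high probability.

Suppose that $s(z)\le(d_\chi-\eta_0)k$. Then both sets on the right of \eqref{two inclusions} lie in one set $A=(A_\sigma)_{C\delta}$ with $\sigma=s(z)+o(k)$ an integer. Moreover $|A|_\delta\le\delta^{\eta_0/2}$ and $|Z|_\delta\ge\delta^{o(1)}|A|_\delta$. So for any fixed $\varepsilon'>0$, with high probability,
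\begin{equation}\label{in sym}
\overline{l(h_t)}\in\bar a(n_t)\,\overline{l(h_0)}\,\Sym_{\varepsilon'}(A).
\end{equation}

Let $\cC$ be the value of $[e]_k$ at $z$. Given $\cC$, there are $e^{o(k)}$ possibilities for $t$, for $\sigma$, for the centers, and for $l(h_0)$ up to $O(\delta)$. Let $Y(\cC)$ be the set of all points $h_tz_*$ that satisfy \eqref{in sym} up to $O(\delta)$ for one of these possibilities. By Markov's inequality, with probability at least $\theta_0-o(1)$ we have $z_t\in Y(\cC)$ for three quarters of the times $t\le T_1$.

Let $\theta'>0$, and choose $c'$ and $\varepsilon'$ by Proposition~\ref{sym} for the parameters $\eta_0/2$ and $\theta'/4$. The map $h\mapsto\overline{l(h)}$ is a rational submersion, and its component in $\sL_j$ depends on only one $G_i$. So the sets $\pr_j^{-1}(B_j)$ give a negligible subset of $Y(\cC)$, and the slabs give polynomial inequalities. Thus $Y(\cC)$ is the union of an $(\varepsilon'/2,k)$-negligible set and a $(\theta',c'k/2)$-special set. These exponents do not depend on $T$.

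\emph{Step 4: the contradiction.}
We now fix the constants. Let $\theta$ be a small multiple of $1/d_0$, and let $\Lambda$ be large in terms of $\theta_0$ and $\tau$. Let $\theta'$ be given by Proposition~\ref{closing lemma}, and then choose $c',\varepsilon'$ as above. Finally let $T/k$ be large. Applying the proposition at scale $c'k/2$, we cover $Y(\cC)$ by sets $Y_d'$ and $Y_d''$ and by a set $\cN(\cC)$ that is $(c_1,k)$-negligible. Here $c_1>0$ is independent of $T$.

Suppose that $z_t\in\cN(\cC)$ for an eighth of the times. Let $p$ and $C_p$ be fixed. If $T/k$ is large, one coordinate of $z$ visits the corresponding set $B_i$ at $p$ times with mutual distances at least $C_pk$. For suitable $C_p$, Lemma~\ref{multiple} bounds the Haar measure of this event by $e^{-c_1pk+o(k)}$. There are $e^{O(k)}$ values of $\cC$, and the marginals of $\mu$ are at most $e^{o(k)}m_i$. So for large $p$ the event has probability $o(1)$.

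The sets $Y_d'$ are visited at a proportion $O(d_0\theta)$ of the times. Hence, with probability at least $\theta_0/2$, some $Y_d''$ is visited at a proportion at least $1/(2d_0)$ of the times. Put $\ell=\ell_d$. The visits that are not followed by another one after a time in $[\theta\Lambda\ell,\Lambda\ell/2]$ have density $O(\theta)$.

Let $Y_d^*$ be the set of points of $X(R)$ with a relation $\Phi$ such that both $\Phi$ and $n\cdot\Phi$ have complexity at most $e^{C\ell}$, for some $n$ within distance $2$ of $[\theta\Lambda\ell,\Lambda\ell]\,b$. By part (3) of the proposition, every visit that is followed as above lies in $Y_d^*$. This set \emph{does not depend on $\cC$}. By almost invariance, $\mu(Y_d^*)\ge\theta_0/(10d_0^2)$ for some $d$.

It remains to see that $Y_d^*$ is special. At most $e^{C\ell}$ isomorphisms $\psi$ occur, and they and their inverses have height at most $e^{C\ell}$. Choose a unit weight vector $w\in\fg_i(\Q_v)$ whose weight is negative on $b$. The bound on $n\cdot\Phi$ shows that the component of
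\[
\Phi w=\Ad(g_j)\psi\Ad(g_i)^{-1}w
\]
in the weights that are non-negative on $b$ has norm at most $e^{C\ell-c\theta\Lambda\ell}$. This component is a polynomial in $g$. It does not vanish identically, since the weights of a nonzero ideal of $\fg_j(\Q_v)$ sum to zero. By compactness its norm is $\gg\|\psi w\|\ge e^{-C\ell}$.

So $Y_d^*$ is $(C/(\theta\Lambda),\,c\theta\Lambda\ell/2)$-special. For large $\Lambda$ this contradicts Lemma~\ref{special small} with $\theta_1=\theta_0/(20d_0^2)$.
\end{proof}

\subsection{Proof of Theorem~\ref{full dimension}}
Let $E'$ be the set of $x$ such that $a(n)x\in E$ for a proportion at least $\beta/2$ of the $n\in[k]^2$. By almost invariance, $\mu(E')\ge\beta/2-o(1)$. Points of $B(e^{-Ck})E'$ visit $E^+$ equally often. So Proposition~\ref{LD}, applied at scale $k_0$, gives $m(B(e^{-Ck})E')\le e^{-c'k}$ with $c'>0$ fixed.

Apply Lemma~\ref{saturation} to $E'$ at scale $Ck$, with $K=2^jk$ for a large fixed $j$. Proposition~\ref{full entropy} also holds at this scale, so the right side is $o(k)$. Hence $\mu(a(-n)E')=o(1)$ for some $n=O(k)$. This contradicts almost invariance. \qed

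\section{The polynomial rate --- proof of Theorem~\ref{main}}\label{rate}

\subsection{A recursion for the entropy deficiency}

\begin{proposition}\label{measure form}
For every $\tau>0$ there is $\kappa>0$ such that the following holds for large $N$. Let $\nu$ be a probability measure with $\pi_{i*}\nu\le\exp(N^\kappa)m_i$ for all $i$, such that $\nu$-a.e.\ point fails alternative \textup{(2)} of Theorem~\ref{main}. Then the average $\mu$ of $\nu$ over $[N]^2$ satisfies $|\mu(f)-m(f)|\le N^{-\kappa}\|f\|_{\Lip}$ for all $f$.
\end{proposition}

\begin{proof}
For an integer $k\geq1$ put
\[
d(k)=\frac1k\sup_\varphi\Bigl(\int\varphi\,d\mu-\log\int e^\varphi\,dm\Bigr)\in[0,1],
\]
where $\varphi$ ranges over the functions $X\to[0,k]$ with Lipschitz constant at most $e^k$. We claim that there are integers $M_1,M_2\ge2$, independent of $\kappa$, such that for $k\ge N^{2\kappa}$
\begin{equation}\label{recursion}
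d(k)\le\tfrac14d(M_1k)+\tfrac14d(M_2k)+O\Bigl(\frac{\log k}k+\frac kN\Bigr).
\end{equation}
Let $M$ be a large integer and $\eta=M^{-2}$. Given $\varphi$, put $\varphi_1=\varphi-\log\int e^\varphi\,dm$. Then
\[
\varphi_1\le\varphi'+k1_{E_0},\qquad\text{where }\varphi'=\min(\varphi_1,\eta k),\quad E_0=\{\varphi_1>\eta k\}.
\]
We estimate the two terms separately.

\emph{The bounded part.}
Let $\Psi=\sum_n\varphi'\circ a(n)$, summed over $n\in C_4k\,[M]^2$. Apply Lemma~\ref{multiple} to the functions $e^{\varphi'-\eta k}$. For a large constant $C_4$ independent of $M$ we get
\[
\int e^\Psi\,dm\le1+O\bigl(M^4e^{M^2\eta k+k-cC_4k}\bigr)\le2.
\]
The function $\max(\Psi,0)$ takes values in $[0,k]$ and has Lipschitz constant at most $e^{C_5Mk}$. Using it as a test function at scale $M_1k$, with $M_1=C_5M$, we obtain
\[
M^2\int\varphi'\,d\mu\le M_1k\,d(M_1k)+O(1+k^2/N).
\]
We take $M=4C_5$. This accounts for the first term of \eqref{recursion}.

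\emph{The small set.}
Let $E$ consist of the points of $E_0$ with $a(n)x\in X(e^k)$ for all $|n|\le2C_1k$. By \eqref{cusp}, $\mu(E_0\setminus E)\ll1/k$. By Markov's inequality, $E$ is $(\eta/2,k)$-small. Let $\beta>0$ be small, let $M'$ be given by Theorem~\ref{full dimension} for $\tau$, $\eta/2$ and $\beta$, and put $T=M'k$. Let $p(x)$ be the proportion of $n\in[T]^2$ with $a(n)x\in E$.

We first show that
\begin{equation}\label{few}
\mu\{p>\beta\}\ll1/k+k/N.
\end{equation}
Discard the part of the average defining $\mu$ that comes from points of $[N]^2$ within $3T$ of the boundary. It has mass $O(k/N)$. If the rest of $\{p>\beta\}$ had mass at least $1/k$, the normalized restriction to it would contradict Theorem~\ref{full dimension}. This proves \eqref{few}.

Next choose $\omega$ with $1_E\le\omega\le1_{E^+}$ and Lipschitz constant $O(e^{C_3k})$. Let $\tilde p\ge p$ be its average over $[T]^2$. Put
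\[
\Psi=c_1T\beta^{-1/2}\min(\tilde p,\beta)\le c_1T\sqrt{\tilde p}.
\]
By Proposition~\ref{LD}, $\int e^\Psi\,dm\ll k^3$ for some $c_1\in(0,1)$ that depends on $\eta$ but not on $\beta$ or $M'$. The function $\Psi$ is a test function at scale $C_6T$, with $C_6$ also independent of $\beta$ and $M'$. Hence
\[
\int\min(p,\beta)\,d\mu\le\frac{C_6\sqrt\beta}{c_1}\,d(C_6T)+O\Bigl(\frac{\log k}k\Bigr).
\]
Choose $\beta$ so that the coefficient is at most $1/4$, and put $M_2=C_6M'$. Since $\mu(E)=\int p\,d\mu+O(k/N)$, this estimate and \eqref{few} complete the proof of \eqref{recursion}.

\emph{Iteration.}
Choose $0<\kappa_0\le1/2$ with $\max(M_1,M_2)^{\kappa_0}\le3/2$. Descending induction from $k\asymp N$ gives
\[
d(k)\ll(k/N)^{\kappa_0}+(\log k)/k\qquad\text{for }k\ge N^{2\kappa}.
\]
Take $\kappa=\kappa_0/20$ and $k=\lceil N^{\kappa_0/2}\rceil$. Then $k\,d(k)\ll\log k$.

Let $f$ be real with mean zero and $\|f\|_{\Lip}\le1$. Take $q=\lceil k^{1/3}\rceil$ points $n$ on a coordinate axis, with spacing $\lceil k^{1/2}\rceil$. Put $\Psi=q^{-1/2}\sum_nf\circ a(n)$. Lemma~\ref{multiple} gives
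\[
\int e^\Psi\,dm\le e+O\bigl(q^2e^{\sqrt q-c\sqrt k}\bigr)\ll1.
\]
The function $\Psi+\sqrt q$ is a test function at scale $k$. So $\sqrt q\,\mu(f)\ll\log k$, and the same holds for $-f$. Thus $|\mu(f)|\ll N^{-\kappa_0/12}\log N$, which proves the proposition.
\end{proof}

\subsection{From measures to points}
We use an elementary form of duality for marginal problems, cf.\ \cite{Kellerer}.

\begin{lemma}\label{duality}
Let $O\subset X$ be open. There are a measure $\nu$ on $O$ with $\pi_{i*}\nu\le m_i$, and sets $B_i$ with $m_i(B_i)\le\nu(O)$, such that $O\subset\bigcup_i\pi_i^{-1}(B_i)$.
\end{lemma}

\begin{proof}
Write $O$ as a countable union of products $O_1\times\dots\times O_r$, and treat them in turn. At each step let $m_i'$ be the part of $m_i$ that has not yet been used, and let $w=\min_im_i'(O_i)$. Add to $\nu$ the product of the measures $m_i'|_{O_i}$, scaled to have mass $w$. This uses up all of $m_i$ on some $O_i$, and we add this $O_i$ to $B_i$. In the end $m_i(B_i)=\pi_{i*}\nu(B_i)\le\nu(O)$.
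\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\kappa$ be as in Proposition~\ref{measure form}, and let $\kappa'>0$ be much smaller. Let $O$ be the set of points that fail both alternatives with exponent $\kappa'$. This set is open.

Take a Lipschitz partition of unity at scale $1/R$ on $X(R)$, with one further function for the complement, where $R=N^{C\kappa'}$. By \eqref{cusp}, every $x\in O$ violates \eqref{equi}, with $N^{-\kappa/2}$ on the right, for one of these $R^C$ functions. Let $\nu$ and $B_i$ be given by Lemma~\ref{duality}.

Suppose $\nu(O)>\exp(-N^{\kappa'})$. Then one of the functions and one sign of the error account for a part of $\nu$ of mass at least $\exp(-N^\kappa)$. The normalization of this part contradicts Proposition~\ref{measure form}. So $m_i(B_i)\le\exp(-N^{\kappa'})$, and the theorem holds with exponent $\kappa'$.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:disjoint}}
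Let $\Phi$ witness that a point is $(\tau,\ell)$-algebraic. Its components of nonzero weight have norm $O(e^{(\tau-c)\ell})$. By the class-$\mathcal A'$ assumption, its component of weight zero intertwines $a_i$ and $a_j$. Also $\|\Phi^{-1}\|\ll\|\Phi\|$, since $\Phi$ preserves Killing forms. So for the two generators $n$ of $\Z^2$,
\[
\Phi^{-1}\Ad a_j(n)\,\Phi=\Ad a_i(n)+O(e^{(2\tau-c)\ell}).
\]

The isomorphisms $\fg_i(\Q_S)\to\fg_j(\Q_S)$ form finitely many orbits under $G_i$. As $\Phi$ runs through one orbit, the left sides run through a conjugacy class of a pair of commuting semisimple elements. Such a class is closed: it is Zariski closed over the algebraic closure \cite{Richardson}, and the orbits in its set of rational points are open. So if $\tau<c/2$ and $\ell$ is large, some relation $\Ad(g_j)\psi\Ad(g_i)^{-1}$ intertwines $\Ad a_i$ and $\Ad a_j$ exactly.

The map $\psi$ integrates to a $\Q$-isomorphism $\GG_i\to\GG_j$. The Haar measure on the closed orbit $\{(g_ih\Gamma_i,g_j\psi(h)\Gamma_j):h\in G_i\}$ has marginals $m_i$ and $m_j$. As the centers are finite, it is invariant under a finite index subgroup of $\Z^2$. Its average over the cosets is a joining that is singular to $m_i\times m_j$, contrary to the assumption.

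Hence alternative (2) does not occur for large $N$. The last assertion follows from the Borel--Cantelli lemma in each $X_i$. \qed

\subsection{Proof of Corollary~\ref{cor:invariant}}
We may assume that $N$ is large. Let $B_i$ be given by Theorem~\ref{main} for $\tau/2$, and put
\[
B_i'=\{x\in X_i:B(e^{-CN})x\subset B_i\}.
\]
There is a function with Lipschitz constant $O(e^{CN})$ between $1_{B_i'}$ and $1_{B_i}$. So $\pi_{i*}\mu(B_i')\ll\exp(-N^\kappa)+\varepsilon e^{CN}$, which is $O(1/N)$ if $N\le c\log(1/\varepsilon)$.

If $x_i\notin B_i'$ for all $i$, then $x$ is within $O(e^{-CN})$ of a point to which Theorem~\ref{main} applies. For large $C$, the orbits of the two points stay exponentially close throughout $[N]^2$. So either $x$ satisfies \eqref{equi} with twice the error, or $a(n)x\in\mathrm{Alg}_N$ for some $n\in[N]^2$. Integrating and using the invariance of $\mu$ gives the first estimate. For disjoint actions, small $\tau$ and large $N$, the set $\mathrm{Alg}_N$ is empty by the previous proof. Taking $N\asymp\log(1/\varepsilon)$ gives the second estimate. \qed

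\end{document}
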